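\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\op}{\operatorname}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\End}{\op{End}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\Aut}{\op{Aut}}
\newcommand{\ind}{\op{ind}}

\begin{document}

\title[Finiteness and uniqueness of Lagrangian self-expanders]{Finiteness and uniqueness of Lagrangian self-expanders via Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

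\begin{abstract}
We prove that the cone in $\C^n$ over any closed Legendrian submanifold of the sphere is the asymptotic cone of only finitely many embedded, zero Maslov, Lagrangian self-expanders. Their number is bounded in terms of the Legendrian isotopy class of the link. The same holds for exact special Lagrangians with prescribed asymptotic potential. As an application, we prove uniqueness when the link is a Legendrian unknot of any dimension or a positive braid knot, and for an open set of configurations of any number of planes in $\C^2$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Self-expanders model the way in which Lagrangian mean curvature flow leaves a conical singularity, and they are used for this purpose in Joyce's program \cite{Joyce}. Examples asymptotic to two transverse planes were found by Anciaux \cite{Anciaux} and by Joyce, Lee and Tsui \cite{JLT}. Lotay and Neves \cite{LN} proved that these are the only zero Maslov expanders asymptotic to two transverse planes in $\C^2$. Later, Imagi, Joyce and Oliveira dos Santos \cite{IJO} used Floer cohomology to prove this in $\C^n$ for $n\geq 3$, together with the corresponding theorem for Lawlor's special Lagrangian necks. Expanders that are entire graphs were studied by Chau, Chen and He \cite{CCH}.

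These results leave open the question of how many expanders come out of a general Lagrangian cone. As far as we know, the number was not known to be finite even for three planes. There are two difficulties. First, the argument of \cite{IJO} rests on a classification of the Floer theoretic objects asymptotic to two planes, and a general cone has no such classification. Second, the link of a cone can have infinitely many exact Lagrangian fillings up to Hamiltonian isotopy \cite{CG}, so uniqueness within each isotopy class would not imply finiteness.

In this paper we prove finiteness for every cone with a smooth link, in every dimension. We make no genericity assumption, and we assume no bound on the topology, the curvature or the Lagrangian angle.

\subsection*{Setup}
Let $n\geq 2$. We equip $\C^n$ with its standard metric and complex structure $J$, and with the forms
\[
\lambda=\frac12\sum_j(x_j\,dy_j-y_j\,dx_j),\qquad \omega=d\lambda,\qquad \Omega=dz_1\wedge\dots\wedge dz_n.
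\]
Apart from cones, all Lagrangians are smooth and properly embedded. A \emph{grading} of a Lagrangian $L$ is a function $\theta:L\to\R$ such that $e^{-i\theta}\Omega|_L$ is real. It exists if and only if the Maslov class vanishes, and on each component it is unique up to adding a multiple of $\pi$. The mean curvature of $L$ is $H=J\nabla\theta$, and $L$ is \emph{special} if $\theta$ is constant. A \emph{potential} of $L$ is a function $f$ with $df=\lambda|_L$, and $L$ is \emph{exact} if it has one.

\begin{defn}
An \emph{expander} is a Lagrangian $L\subset\C^n$ with zero Maslov class such that $H=\frac12\mathbf x^\perp$, where $\mathbf x^\perp$ is the normal part of the position vector.
\end{defn}

\begin{rmk}\label{rmk:potential}
The equation says that $\sqrt t\,L$ is a mean curvature flow. For $v$ tangent to $L$ we have $\lambda(v)=\frac12\langle J\mathbf x^\perp,v\rangle$, so the equation is equivalent to $\lambda|_L=-d\theta$. In particular expanders are exact. We always give a graded expander the potential $f=-\theta$. When we count expanders, we count the underlying submanifolds.
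\end{rmk}

Let $\Lambda\subset S^{2n-1}$ be a closed embedded Legendrian, not necessarily connected, and let $C_\Lambda\subset\C^n\setminus\{0\}$ be the cone over it.

\begin{defn}
A Lagrangian $L$ is \emph{asymptotic to} $C_\Lambda$ if $tL$ converges to $C_\Lambda$ as $t\to0$, smoothly and with multiplicity one on compact subsets of $\C^n\setminus\{0\}$.
\end{defn}

In this case $L$ is a graph over $C_\Lambda$ outside a compact set. A grading of $L$ converges at infinity to a grading of $C_\Lambda$, which we regard as a function on $\Lambda$ and call the \emph{induced grading}.

\subsection*{Main results}

\begin{thm}\label{thm:finite}
For every closed Legendrian $\Lambda\subset S^{2n-1}$ there is an integer $N(\Lambda)$, depending only on the Legendrian isotopy class of $\Lambda$, such that at most $N(\Lambda)$ expanders are asymptotic to $C_\Lambda$.
\end{thm}

In particular, any finite union of pairwise transverse Lagrangian planes in $\C^n$ has only finitely many expanders. Special Lagrangians can be rescaled, so to count them we have to fix one more piece of asymptotic data.

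\begin{thm}\label{thm:special}
For every function $f_\infty$ on $\Lambda$, there are at most $N(\Lambda)$ connected exact special Lagrangians that are asymptotic to $C_\Lambda$ and have a potential converging uniformly to $f_\infty$ at infinity.
\end{thm}

Uniqueness fails for some cones; see Remark~\ref{rmk:nonunique}. The proof shows that it does hold whenever a certain moduli space of sheaves attached to $\Lambda$ is irreducible (Proposition~\ref{prop:criterion}). This gives the following theorem. Rainbow closures and their standard gradings are recalled in Section~\ref{sec:examples}.

\begin{thm}\label{thm:unique}
\begin{enumerate}
\item If $\Lambda$ is Legendrian isotopic to the unknot $\R^n\cap S^{2n-1}$, then at most one expander is asymptotic to $C_\Lambda$.
\item If $n=2$ and $\Lambda$ is Legendrian isotopic to the rainbow closure of a positive braid, then at most one connected expander is asymptotic to $C_\Lambda$ and induces the standard grading. If moreover $\Lambda$ is a knot, then at most one expander is asymptotic to $C_\Lambda$.
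\end{enumerate}
\end{thm}

Part (1) applies to the gradient graph of any function on $\R^n$ that is homogeneous of degree two and smooth away from the origin. No bound on its Hessian is needed, and the expander is not assumed to be a graph. Part (2) applies to the positive torus knots of maximal Thurston--Bennequin number. Most of these have infinitely many Hamiltonian isotopy classes of fillings \cite{CG}, and yet each cone has at most one expander.

\begin{cor}\label{cor:planes}
Let $A_1,\dots,A_m$ be real symmetric $2\times2$ matrices with $\det(A_i-A_j)<0$ for $i\neq j$, and let $\Pi_j=\{x+iA_jx\,|\,x\in\R^2\}$. There is at most one connected expander asymptotic to $\Pi_1\cup\dots\cup\Pi_m$ whose grading tends to $\op{tr}\arctan A_j$ along $\Pi_j$ for every $j$.
\end{cor}

A connected group acts trivially on a finite set, so Theorem~\ref{thm:finite} also implies the following.

\begin{cor}
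If a closed connected subgroup of $U(n)$ preserves $C_\Lambda$, then it preserves every expander asymptotic to $C_\Lambda$.
\end{cor}

We do not address the existence of expanders, nor expanders that are only immersed or have nonzero Maslov class.

\subsection*{Guide to the rest of the paper}
In Section~\ref{sec:fillings} we cut off an asymptotically conical Lagrangian to obtain a filling of $\Lambda$, and we recall the Floer cohomology of fillings.

In Section~\ref{sec:rigidity} we show that two expanders are equal as soon as their fillings become isomorphic for \emph{some} choice of rank one local systems. The reason is a positivity property: the expander equation forces intersection points of index $0$ to have nonnegative action. The comparison of index with Lagrangian angle is due to Thomas and Yau \cite{TY}, and for expanders to \cite{IJO}. We combine it with a bump function argument, in the manner of Viterbo's proof that the spectral norm is nondegenerate \cite{Viterbo}.

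In Section~\ref{sec:finiteness} we construct a scheme of finite type, depending only on the Legendrian isotopy class of $\Lambda$, in which the rank one local systems on any connected filling sweep out a set with nonempty interior. By Section~\ref{sec:rigidity}, different expanders give disjoint sets. Hence each irreducible component accounts for at most one expander. The principle that fillings give open charts in moduli spaces of sheaves is taken from \cite{STWZ,JT}; see also \cite{TV}. We prove the version that we need.

In Section~\ref{sec:examples} we treat unknots, positive braids and planes.

\section{Fillings}\label{sec:fillings}

\begin{defn}
A \emph{filling} of $\Lambda$ is an exact graded Lagrangian $K\subset\C^n$ that agrees with $C_\Lambda$ outside a compact set.
\end{defn}

\subsection*{Truncation}
Put $s=|\mathbf x|^2$. A neighborhood of $\Lambda$ in $S^{2n-1}$ is strictly contactomorphic to a neighborhood of the zero section in the $1$-jet space $J^1\Lambda$. This gives coordinates $(s,q,p,z)$ on a conical neighborhood of $C_\Lambda$, in which
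\[
\lambda=s(dz-p\,dq)=d(sz)-(z\,ds+sp\,dq).
\]
We regard this neighborhood as a subset of $T^*((0,\infty)\times\Lambda)$, with tautological form $z\,ds+sp\,dq$.

Let $L$ be an exact graded Lagrangian asymptotic to $C_\Lambda$. For large $s$ it is a graph over the variables $(s,q)$, and $p,z\to0$ uniformly as $s\to\infty$. Assume that its potential $f(s,q)$ converges uniformly to a function $f_\infty(q)$. For an expander this holds by Remark~\ref{rmk:potential}, and $-f_\infty$ is the induced grading.

\begin{lemma}\label{lem:end}
For large $s$, the Lagrangian $L$ is the graph of $d\varphi$ for a function $\varphi$ such that $f=s\partial_s\varphi-\varphi$ and $\varphi\to-f_\infty$ uniformly as $s\to\infty$.
\end{lemma}
\begin{proof}
Let $\varphi=sz-f$. Then $d\varphi=z\,ds+sp\,dq$ on $L$, so $L$ is the graph of $d\varphi$ and $z=\partial_s\varphi$. Since $\varphi/s\to0$ and $\partial_s(\varphi/s)=f/s^2$, we have
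\[
\varphi(s,q)=-s\int_s^\infty f(\sigma,q)\,\sigma^{-2}\,d\sigma.
\]
The right-hand side converges uniformly to $-f_\infty(q)$.
\end{proof}

Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. For large $S$, the \emph{truncation} $L_S$ is obtained from $L$ by replacing $\varphi$ with $\chi(s/S)\varphi$. It is a filling of $\Lambda$, it is diffeomorphic to $L$, and it agrees with $L$ on $\{s\leq S\}$. It inherits a grading, and on $\{s\geq S\}$ its potential is
\begin{equation}\label{eq:truncated potential}
\chi(s/S)\,f+(s/S)\,\chi'(s/S)\,\varphi .
\end{equation}
The truncations for different large $S$ are related by compactly supported Hamiltonian isotopies, because $\partial_S(\chi(s/S)\varphi)$ has compact support.

\subsection*{Index and action}
Let $K_0,K_1$ be Lagrangians with gradings $\theta_0,\theta_1$ and potentials $f_0,f_1$, and let $y$ be a transverse intersection point. In suitable unitary coordinates, $T_yK_1=\R^n$ and $T_yK_0=e^{i\alpha_1}\R\times\dots\times e^{i\alpha_n}\R$ with $\alpha_j\in(0,\pi)$.

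\begin{defn}
The \emph{index} and the \emph{action} of $y$, as a generator of $CF^*(K_0,K_1)$, are
\[
\ind y=\frac1\pi\Big(\sum_j\alpha_j+\theta_1(y)-\theta_0(y)\Big),\qquad \mathcal A(y)=f_1(y)-f_0(y).
\]
\end{defn}

In particular,
\begin{equation}\label{eq:index zero}
\ind y=0\quad\Longrightarrow\quad\theta_0(y)>\theta_1(y).
\end{equation}

\begin{rmk}\label{rmk:morse}
Suppose that $K_0$ is the graph of $dh$ in a Weinstein neighborhood of $K_1$, with the induced grading and potential. Our sign convention is that the graph of $dh$ over $\R^n$ is $\{x+i\nabla h(x)\}$. Then the generators are the critical points of $h$, the index is the Morse index, and the action is the value of $h$. Over $C_\Lambda$, the graph of $d(\epsilon s)$ is the cone over the image of $\Lambda$ under the Reeb flow for time $\epsilon$.
\end{rmk}

\subsection*{Floer cohomology}
Let $\kk$ be an algebraically closed field of characteristic $2$, so that no spin structures are needed. Let $\mathcal F(\Lambda)$ be the cohomological infinitesimal Fukaya category of $\Lambda$. Its objects are pairs $(K,E)$, where $K$ is a filling and $E$ is a finite rank $\kk$-local system on $K$. Its morphism spaces are
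\[
\Hom^*((K,E),(K',E'))=HF^*((K^+,E),(K',E')),
\]
where $K^+$ is obtained by pushing $K$ slightly in the positive Reeb direction at infinity. We use the following standard facts; see \cite{Seidel,NZ,GPS1}.
\begin{itemize}
\item[(F1)] Compactly supported Hamiltonian isotopies do not change the isomorphism class of an object.
\item[(F2)] $\Hom^*((K,E),(K,E'))\cong H^*(K;\Hom(E,E'))$.
\item[(F3)] Composition counts pseudoholomorphic triangles. By Stokes' theorem, a triangle with inputs $y_{01}\in CF^*(K_0,K_1)$, $y_{12}\in CF^*(K_1,K_2)$ and output $y_{02}\in CF^*(K_0,K_2)$ has area
\[
\mathcal A(y_{02})-\mathcal A(y_{01})-\mathcal A(y_{12})\geq0 .
\]
\end{itemize}

\section{Rigidity via action and index}\label{sec:rigidity}

\begin{thm}\label{thm:rigidity}
Let $L,L'$ be connected exact graded Lagrangians asymptotic to $C_\Lambda$, whose potentials converge uniformly to the same function at infinity. Assume that they are both expanders, or that they are both special with the same constant grading. If
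\[
(L_S,E)\cong(L'_S,E')\quad\text{in }\mathcal F(\Lambda)
\]
for some rank one local systems $E,E'$ and large $S$, then $L=L'$.
\end{thm}

We argue by contradiction. By symmetry, we may assume that there is a point $x\in L\setminus L'$. Fix a small closed ball $B$ around $x$ that is disjoint from $L'$ and meets $L$ in a disc. Inside $B$, fix a Weinstein chart for $L$, with coordinates $q$ on $L$ centered at $x$. Let $\beta$ be a nonincreasing function of $|q|^2$, compactly supported in the chart, with $\beta(x)=1$. Choose $c>0$ so small that the graph of $-c\,d\beta$ over the support of $\beta$ lies in the chart. Finally, fix $\delta$ with $0<2\delta<c$.

\subsection*{Positivity}

\begin{claim}\label{claim:positivity}
There are fillings $K,K'$, obtained from $L_S,L'_S$ by compactly supported Hamiltonian isotopies, such that $K\cap B=L\cap B$ and $K'\cap B=\emptyset$, and such that at every point of $K\cap K'$
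\begin{equation}\label{eq:positivity}
\begin{aligned}
\theta_K\geq\theta_{K'}\quad&\Longrightarrow\quad f_{K'}-f_K\geq-\delta,\\
\theta_{K'}\geq\theta_K\quad&\Longrightarrow\quad f_K-f_{K'}\geq-\delta.
\end{aligned}
\end{equation}
\end{claim}
\begin{proof}
Let $f,f'$ be the potentials of $L,L'$, and let $\varphi,\varphi'$ be as in Lemma~\ref{lem:end}. Both $f-f'$ and $\varphi-\varphi'$ tend to $0$ uniformly as $s\to\infty$. So by \eqref{eq:truncated potential}, if $S$ is large then the potentials of $L_S$ and $L'_S$ differ by at most $\delta/2$ at every intersection point with $s\geq S/4$. We also take $S$ so large that $B\subset\{s<S/4\}$. There are two cases.

\emph{Expanders.} Let $K=L_S$ and $K'=L'_S$. At an intersection point with $s\geq S/4$, both conclusions in \eqref{eq:positivity} hold. At an intersection point with $s\leq S/4$ we have $f_{K'}-f_K=\theta_K-\theta_{K'}$ by Remark~\ref{rmk:potential}, which gives \eqref{eq:positivity}.

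\emph{Special Lagrangians.} Solve the Dirichlet problems $\Delta u=-f$ on $L\cap\{s\leq S\}$ and $\Delta u'=-f'$ on $L'\cap\{s\leq S\}$, where $\Delta=\op{div}\nabla$. Extend $u,u'$ to compactly supported functions on $L_S,L'_S$. Multiply $u$ by a cutoff function that vanishes near $B$ and equals $1$ near $L'_S$. Let $K,K'$ be the graphs of $\tau\,du,\tau\,du'$ over $L_S,L'_S$, where $\tau>0$ is small. The potentials change by $O(\tau)$, and every point of $K\cap K'$ is close to a point of $L_S\cap L'_S$. Hence $|f_K-f_{K'}|\leq\delta$ at the intersection points with $s\geq S/2$, once $\tau$ is small.

Over a special Lagrangian, the grading of the graph of $\tau\,du$ differs from the original constant by $\tau\Delta u+O(\tau^2)$. So at the intersection points with $s\leq S/2$,
\[
\theta_K-\theta_{K'}=\tau\,(f_{K'}-f_K)+O(\tau^2),
\]
with a uniform error term. Dividing by $\tau$ gives \eqref{eq:positivity} for small $\tau$.
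\end{proof}

\subsection*{The triangle}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Let $K,K'$ be as in Claim~\ref{claim:positivity}. By (F1), $(K,E)\cong(K',E')$. Choose Weinstein neighborhoods of $K$ and $K'$ that agree at infinity with the one of Section~\ref{sec:fillings}. We require the neighborhood of $K$ to extend the chart fixed above.

Since $K$ is connected, it carries a Morse function $h_0$ that equals $|q|^2$ near the support of $\beta$, equals $2s$ outside a compact set, and has $x$ as its only local minimum. Let $h_1$ be a function on $K'$ that equals $s$ outside a compact set. For small $\epsilon>0$ put
\begin{align*}
K_0&=\text{the graph of }d(-c\beta+\epsilon h_0)\text{ over }K,\\
K_1&=\text{the graph of }d(\epsilon h_1)\text{ over }K',\\
K_2&=K.
\end{align*}
These three Lagrangians are pairwise disjoint outside a compact set that is independent of $\epsilon$. After a small perturbation of $h_1$, they are pairwise transverse and have no common point. For small $\epsilon$ we also have $K_1\cap B=\emptyset$.

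The function $-c\beta+\epsilon h_0$ has the same critical points as $h_0$, with the same Morse indices. By Remark~\ref{rmk:morse}, the point $x$ is the only generator of $CF^*(K_0,K_2)$ of index $0$, and $\mathcal A(x)=-c$.

The isomorphism and its inverse are represented by cocycles in $CF^0(K_0,K_1)$ and $CF^0(K_1,K_2)$, with coefficients in the local systems. Their product represents the identity of $(K,E)$, which is nonzero by (F2). Hence there is a pseudoholomorphic triangle with output $x$ whose inputs $y_{01}\in K_0\cap K_1$ and $y_{12}\in K_1\cap K_2$ both have index $0$. By (F3),
\begin{equation}\label{eq:triangle}
\mathcal A(y_{01})+\mathcal A(y_{12})\leq-c .
\end{equation}

Now let $\epsilon\to0$. The inputs lie in a fixed compact set and outside $B$. There $K_0$ converges smoothly to $K$ and $K_1$ converges smoothly to $K'$, together with their gradings and potentials. Along a subsequence, $y_{01}$ and $y_{12}$ converge to points $y$ and $y'$ of $K\cap K'$. By \eqref{eq:index zero},
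\[
\theta_K(y)\geq\theta_{K'}(y),\qquad \theta_{K'}(y')\geq\theta_K(y').
\]
So by \eqref{eq:positivity}, the left-hand side of \eqref{eq:triangle} converges to
\[
\big(f_{K'}(y)-f_K(y)\big)+\big(f_K(y')-f_{K'}(y')\big)\geq-2\delta>-c .
\]
This is a contradiction.
\end{proof}

\section{Finiteness via constructible sheaves}\label{sec:finiteness}

\subsection*{The sheaf of a filling}
A Legendrian isotopy extends to a Hamiltonian isotopy of $\C^n$ that is conical at infinity. So $\mathcal F(\Lambda)$ depends only on the Legendrian isotopy class of $\Lambda$. As a Liouville manifold, $\C^n$ is the completion of the unit cotangent bundle of a disc, and we may isotope $\Lambda$ into the cosphere bundle over the interior of the disc. In this standard way we regard $\Lambda$ as a Legendrian in $S^*\R^n\subset S^*S^n$, where $S^n=\R^n\cup\{\infty\}$. Fillings become Lagrangians in $T^*S^n$ that avoid the fiber over $\infty$, and their Floer cohomology is unchanged.

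We fix one such representative of the isotopy class, which we take to be real analytic. We also fix a subanalytic Whitney triangulation of $S^n$ such that $\Lambda$ is contained in the union of the conormals of the simplices. Let $\Gamma$ be the incidence algebra over $\kk$ of the poset of simplices. It is finite dimensional and has finite global dimension. The bounded derived category $D^b(\Gamma)$ of finite dimensional $\Gamma$-modules is the derived category of sheaves on $S^n$ that are constructible for the triangulation.

We use the correspondence between Lagrangians and sheaves of Nadler and Zaslow \cite{NZ,Nadler}, in the form proved by Ganatra, Pardon and Shende.

\begin{thm}[Theorem 1.1 and Section 6 in \cite{GPS3}]\label{thm:sheaves}
There is a functor $\Phi:\mathcal F(\Lambda)\to D^b(\Gamma)$, bijective on morphisms of every degree, with the following properties for every connected filling $K$.
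\begin{enumerate}
\item The sheaf $\Phi(K,E)$ vanishes near $\infty$, and its singular support at infinity lies in $\Lambda$.
\item The microstalk of $\Phi(K,E)$ at a point of $\Lambda$ is the fiber of $E$, naturally in $E$. It is placed in a single degree, which depends only on the induced grading at that point and changes by one when $\pi$ is added to that grading.
\item There is a bounded complex $\mathcal P_K$ of $\Gamma\otimes\kk[\pi_1K]$-modules such that
\[
\Phi(K,E)=\mathcal P_K\otimes_{\kk[\pi_1K]}E .
\]
Its terms have the form $P\otimes\kk[\pi_1K]$, with $P$ a finite dimensional projective $\Gamma$-module.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk:construction}
We recall how this statement is read off from \cite{GPS3}. A small negative push-off of a filling is an object of the wrapped Fukaya category of $T^*S^n$ stopped at $\Lambda$. This embeds $\mathcal F(\Lambda)$ fully faithfully in the proper modules over that category, which are identified with constructible sheaves singularly supported in $\Lambda$. Stalks are Floer complexes with cotangent fibers, and microstalks are Floer complexes with linking discs. A linking disc meets the filling in one point, which gives (2). The $\Gamma$-module is made of the Floer complexes with finitely many test discs, one for each simplex. With coefficients in $\kk[\pi_1K]$ these complexes are finite and free, and the bar construction over the poset is finite, which gives (3). Local systems are carried through these constructions by weighting each curve with its parallel transport; compare Remark 1.3 in \cite{CDGG}. Other conventions replace $\Phi$ by its dual, which makes no difference below.
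\end{rmk}

\begin{lemma}\label{lem:extensions}
Let $K$ be a connected filling and write $\Phi(E)=\Phi(K,E)$. The functor $E\mapsto\mathcal P_K\otimes_{\kk[\pi_1K]}E$ induces bijections
\[
\Ext^j_{\kk[\pi_1K]}(E,E')\to\Hom(\Phi(E),\Phi(E')[j]),\qquad j=0,1.
\]
\end{lemma}
\begin{proof}
The maps are defined and linear because $\mathcal P_K$ is free over $\kk[\pi_1K]$. For $j=0,1$ the left-hand side is $H^j(K;\Hom(E,E'))$. By (F2) and full faithfulness, the two sides have the same finite dimension, so we only need injectivity. For $j=0$ it follows from Theorem~\ref{thm:sheaves}(2). For $j=1$, suppose that the class of an extension $0\to E'\to E''\to E\to0$ maps to zero. Then $\Phi(E'')\to\Phi(E)$ has a section in $D^b(\Gamma)$. By the case $j=0$, this section comes from a section of $E''\to E$.
\end{proof}

\subsection*{A scheme of finite type}
For a finite dimensional graded projective $\Gamma$-module $P$, let
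\[
X_P=\{d\in\End^1_\Gamma(P)\,|\,d^2=0\}.
\]
This is an affine scheme of finite type over $\kk$. The smooth algebraic group $\Aut(P)$ of degree zero automorphisms acts on it by conjugation. Every object of $D^b(\Gamma)$ has a minimal projective model $(P,d)$, which is unique up to isomorphism of complexes.

\begin{lemma}\label{lem:bounded}
There is a finite set $\mathscr P$ of graded projective $\Gamma$-modules with the following property. Every connected filling $K$ has a grading for which the minimal model of $\Phi(K,\kk)$ has its underlying graded module in $\mathscr P$.
\end{lemma}
\begin{proof}
Let $M=\Phi(K,\kk)$. The wrapped category in Remark~\ref{rmk:construction} is generated by the fiber over $\infty$ and the linking discs \cite{GPS2}. So on sheaves singularly supported in $\Lambda$, the stalk functor along any simplex is a finite iterated extension of shifts of the stalk at $\infty$ and of microstalks. By Theorem~\ref{thm:sheaves}(1) and (2), the total dimension of $H^*(M)$ is therefore at most a constant $C$ that does not depend on $K$.

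By (F2), $\Hom(M,M)=\kk$, so $M$ is indecomposable. Let $g$ be the global dimension of $\Gamma$. Suppose that $H^j(M)=0$ for $a<j<b$, where $b-a>g$. Then $\Hom(\tau_{\geq b}M,\tau_{\leq a}M[1])=0$, so $M\cong\tau_{\leq a}M\oplus\tau_{\geq b}M$ and one of the summands vanishes. Hence the cohomology of $M$ lies in an interval of length at most $Cg$. After changing the grading of $K$, we may assume that this interval is $[0,Cg]$.

The multiplicity in degree $j$ of the projective cover of a simple module $V$ in the minimal model is $\dim\Hom(M,V[-j])$. This number is bounded independently of $K$, and it vanishes unless $-g\leq j\leq Cg$.
\end{proof}

We will use the following observation twice.

\begin{rmk}\label{rmk:cancellation}
Let $Z$ be a scheme of finite type over $\kk$, and consider a bounded complex of the form $(P'\otimes\mathcal O_Z,d')$, with $P'$ a finite dimensional graded projective $\Gamma$-module. Its fiber at a closed point $z_0$ is the direct sum of a minimal complex $(P,d_0)$ and the cone of an isomorphism. The corresponding block of $d'$ remains invertible on an open neighborhood $Z'$ of $z_0$. Cancelling that block by Gaussian elimination gives a homotopy equivalent complex $(P\otimes\mathcal O_{Z'},d)$. In other words, it gives a morphism $Z'\to X_P$ that sends $z_0$ to $d_0$ and represents the given family.
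\end{rmk}

\subsection*{Open charts}

\begin{prop}\label{prop:open}
Let $K$ be a connected filling, and let $(P,d_0)$ be the minimal model of $\Phi(K,\kk)$. Then $d_0$ has an open neighborhood $U_K\subset X_P$ such that, for every closed point $d\in U_K$, the complex $(P,d)$ is isomorphic to $\Phi(K,E)$ for some rank one local system $E$.
\end{prop}
\begin{proof}
Let $T=\op{Spec}\kk[H_1(K;\Z)]$ be the scheme of rank one local systems, which need not be reduced. Apply Remark~\ref{rmk:cancellation} to the family $\mathcal P_K\otimes_{\kk[\pi_1K]}\mathcal O_T$. We obtain an open neighborhood $T'$ of the trivial local system and a morphism $T'\to X_P$, $\rho\mapsto d_\rho$. Define
\[
\mu:Y=T'\times\Aut(P)\to X_P,\qquad\mu(\rho,\gamma)=\gamma\, d_\rho\,\gamma^{-1}.
\]
We show that $\mu$ is smooth at $y_0=(1,\op{id})$. Smooth morphisms are open and $\kk$ is algebraically closed, so we can then take $U_K$ to be the image of the smooth locus of $\mu$.

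\medskip\noindent
{\bf Step 1. The differential of $\mu$ at $y_0$ is surjective.}
The tangent space of $X_P$ at $d_0$ is the space of degree one cocycles in $\End_\Gamma(P,d_0)$. The tangent space of $\Aut(P)$ maps onto the coboundaries. The quotient is $\Hom(\Phi(\kk),\Phi(\kk)[1])$. A tangent vector to $T$ at $1$ is a self-extension of the trivial local system, and its image in this quotient is the class of the induced self-extension of $\Phi(\kk)$. By Lemma~\ref{lem:extensions}, every class arises in this way.

\medskip
To check the infinitesimal criterion for smoothness, let $R$ be a local Artinian $\kk$-algebra with residue field $\kk$. Let $t\neq0$ be an element of the maximal ideal $\mathfrak m$ with $t\mathfrak m=0$, and put $\bar R=R/(t)$. Suppose that we are given $\bar y=(\bar\rho,\bar\gamma)\in Y(\bar R)$ lying over $y_0$, and $d\in X_P(R)$ lifting $\bar d=\mu(\bar y)$. We must lift $\bar y$ to a point $y\in Y(R)$ with $\mu(y)=d$.

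\medskip\noindent
{\bf Step 2. The point $\bar y$ has some lift to $Y(R)$.}
Since $\Aut(P)$ is smooth, we only need to lift $\bar\rho$. Let $\bar E$ be the local system of free rank one $\bar R$-modules defined by $\bar\rho$. It has finite rank over $\kk$, and $\Phi(\bar E)$ is $\bar R$-linearly homotopy equivalent to $(P\otimes\bar R,\bar d)$. There is a short exact sequence of complexes
\begin{equation}\label{eq:small extension}
0\to(P,d_0)\xrightarrow{\ t\ }(P\otimes R,d)\to(P\otimes\bar R,\bar d)\to0 .
\end{equation}
By Lemma~\ref{lem:extensions}, there is an extension of local systems
\[
0\to\kk\to E\to\bar E\to0
\]
whose image under $\Phi$ is isomorphic to \eqref{eq:small extension} as an exact triangle, by an isomorphism that is the given one on the two outer terms.

The ring $R$ acts on the middle term of \eqref{eq:small extension}. By Lemma~\ref{lem:extensions} again, this defines a $\kk$-algebra homomorphism $R\to\End_{\kk[\pi_1K]}(E)$, and $E\to\bar E$ is $R$-linear. On $P\otimes R$, multiplication by $t$ is reduction modulo $\mathfrak m$ followed by the first map in \eqref{eq:small extension}. Hence $t$ acts on $E$ as the composition
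\[
E\to\bar E\to\bar E/\mathfrak m\bar E=\kk\to E.
\]
Let $e$ be an element of a fiber of $E$ that lifts a generator of $\bar E$. Then $te$ spans the kernel of $E\to\bar E$, so $e$ generates the fiber over $R$. The fiber has the same dimension as $R$, so it is free of rank one. The monodromy of $E$ is therefore a character $\pi_1K\to R^\times$ that lifts $\bar\rho$.

\medskip\noindent
{\bf Step 3. The lift can be corrected.}
Let $y_1$ be a lift of $\bar y$. Then $d-\mu(y_1)=t\xi$ for a tangent vector $\xi$ to $X_P$ at $d_0$. By Step 1, $\xi$ is the image of a tangent vector $\eta$ to $Y$ at $y_0$. The lift $y=y_1+t\eta$ satisfies $\mu(y)=d$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:finite} and~\ref{thm:special}]
Let $N_0(\Lambda)$ be the number of irreducible components of $X=\coprod_{P\in\mathscr P}X_P$. It is finite, and it was defined using only the fixed representative of the Legendrian isotopy class.

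Let $L$ be a connected expander asymptotic to $C_\Lambda$. Grade it so that Lemma~\ref{lem:bounded} applies to its truncation, and let $U_L\subset X$ be the nonempty open set given by Proposition~\ref{prop:open}. Suppose that $U_L$ meets $U_{L'}$ for a second connected expander $L'$. Then the two sets share a closed point, so $\Phi(L_S,E)\cong\Phi(L'_S,E')$ for some rank one local systems $E,E'$. By full faithfulness, $(L_S,E)\cong(L'_S,E')$. By Theorem~\ref{thm:sheaves}(2), the gradings induced on $\Lambda$ by $L$ and $L'$ agree. Hence the potentials $-\theta_L$ and $-\theta_{L'}$ have the same limit, and Theorem~\ref{thm:rigidity} gives $L=L'$.

The sets $U_L$ are thus pairwise disjoint. Any two nonempty open subsets of an irreducible space meet, so each irreducible component of $X$ meets at most one $U_L$. Therefore there are at most $N_0(\Lambda)$ connected expanders.

The same argument bounds the number of special Lagrangians in Theorem~\ref{thm:special} by $N_0(\Lambda)$. In that case the potentials have the same limit by hypothesis, and the constant gradings agree because the induced gradings do.

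Finally, an expander has no compact component, since $\Delta|\mathbf x|^2=2n+|\mathbf x^\perp|^2>0$ on it. So its components determine a partition of $\Lambda$ into unions of components, and each of them is asymptotic to the cone over one part. We may take
\[
N(\Lambda)=\sum_{\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_r}N_0(\Lambda_1)\cdots N_0(\Lambda_r),
\]
where the sum runs over all such partitions.
\end{proof}

\section{Examples}\label{sec:examples}

We begin with a criterion for uniqueness. Fix a grading of $C_\Lambda$. We call a sheaf \emph{admissible} if it has the properties in Theorem~\ref{thm:sheaves}(1) and (2) for this grading, with one dimensional microstalks. An \emph{algebraic family of sheaves} over a variety $Z$ is a vector bundle on $Z$ with an $\mathcal O_Z$-linear action of $\Gamma$, placed in a single degree.

\begin{prop}\label{prop:criterion}
Suppose that there is an algebraic family over an irreducible variety $Z$ that contains every admissible sheaf up to isomorphism. Then at most one connected expander is asymptotic to $C_\Lambda$ and induces the given grading.
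\end{prop}
\begin{proof}
Let $L$ be such an expander, and let $z_0\in Z$ represent $\Phi(L_S,\kk)$. Near $z_0$, the bar resolution of the family is a complex of the kind considered in Remark~\ref{rmk:cancellation}. So it gives a morphism from a neighborhood of $z_0$ to $X_P$ that sends $z_0$ to the minimal model $d_0$. The preimage of the open set in Proposition~\ref{prop:open} is a nonempty open set $Z_L\subset Z$. Each of its closed points represents $\Phi(L_S,E)$ for some rank one $E$.

If $L'$ is another such expander, then $Z_L$ and $Z_{L'}$ meet because $Z$ is irreducible. Theorem~\ref{thm:rigidity} now gives $L=L'$.
\end{proof}

If $\Lambda$ is connected, then every expander asymptotic to $C_\Lambda$ is connected. Moreover, the grading of the cone is unique up to a multiple of $\pi$, so every expander can be graded to induce a given one.

\subsection*{Unknots}
\begin{proof}[Proof of Theorem~\ref{thm:unique}(1)]
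The unknot is Legendrian isotopic to a cosphere of $S^*\R^n$, and hence to the outward conormal of a round ball. An admissible sheaf vanishes outside the ball, and inside the ball it is constant of rank one. Its singular support determines it along the boundary sphere, and the grading determines its degree. So Proposition~\ref{prop:criterion} applies with $Z$ a point.
\end{proof}

\subsection*{Positive braids}
Let $\sigma_{i_1}\cdots\sigma_{i_\ell}$ be a positive braid on $m$ strands. Draw it horizontally as a front, and join its ends by $m$ nested arcs that pass above it, using $m$ cusps on each side. The resulting Legendrian link is the \emph{rainbow closure} of the braid. The \emph{standard grading} is the one whose Maslov potential has the same value on all strands of the braid. It is defined up to an overall shift. A Legendrian isotopy from the rainbow closure to $\Lambda$ carries it to a grading of $C_\Lambda$, and Theorem~\ref{thm:unique}(2) refers to a fixed such isotopy.

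\begin{proof}[Proof of Theorem~\ref{thm:unique}(2)]
By Sections 5 and 6 of \cite{STZ}, an admissible sheaf for the standard grading is concentrated in a single degree, and it is equivalent to the following data:
\begin{itemize}
\item an $m$-dimensional vector space $V$, which is the stalk in the region between the braid and the arcs;
\item complete flags $F_0,\dots,F_\ell$ in $V$, read off between consecutive crossings, such that $F_{j-1}$ and $F_j$ differ exactly in dimension $i_j$;
\item a complete flag $G$ in $V$, given by the arcs, that is transverse to $F_0$ and to $F_\ell$.
\end{itemize}
Up to isomorphism we may fix $V$, $G$ and $F_0$. Given $F_{j-1}$, the possible flags $F_j$ form an affine line. Transversality of $F_\ell$ and $G$ is an open condition. So the remaining data form an open subset $Z$ of an iterated bundle of affine lines, which is irreducible. The tautological bundles define an algebraic family over $Z$, and Proposition~\ref{prop:criterion} applies.
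\end{proof}

\subsection*{Planes}
\begin{proof}[Proof of Corollary~\ref{cor:planes}]
Write $A_j=B_j+a_jI$ with $B_j$ traceless. For $t\in[0,1]$,
\[
\det\big(B_i-B_j+t(a_i-a_j)I\big)=\det(B_i-B_j)+t^2(a_i-a_j)^2\leq\det(A_i-A_j)<0 .
\]
So we can deform the $A_j$ to the $B_j$, and then to $\epsilon B_j$ for small $\epsilon>0$, while the planes stay pairwise transverse. This is a Legendrian isotopy of the link, and the gradings $\op{tr}\arctan$ vary continuously along it.

At the end of the isotopy, the link lies in a neighborhood $J^1S^1$ of the unknot $\R^2\cap S^3$. After rescaling and a small perturbation, its front consists of the graphs of the functions $\psi\mapsto\op{Re}(c_je^{2i\psi})$, where the $c_j\in\C$ are distinct. The points $c_je^{2i\psi}$ make two full turns together as $\psi$ runs around the circle. So this front is the closure of the square of the positive full twist. All gradings are close to $0$, so all strands have the same Maslov potential.

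The satellite of the unknot whose pattern is a positive braid followed by one full twist is Legendrian isotopic to the rainbow closure of that braid; see Section 2 of \cite{CN}. Hence the link of $\Pi_1\cup\dots\cup\Pi_m$ is Legendrian isotopic to the rainbow closure of the full twist, and the given grading is the standard one. The corollary follows from Theorem~\ref{thm:unique}(2).
\end{proof}

\begin{rmk}\label{rmk:nonunique}
The bound in Theorem~\ref{thm:finite} cannot always be taken to be $1$. For $0<\alpha<\pi/n$ there is an expander asymptotic to $\R^n\cup e^{i\alpha}\R^n$ of the form $\{\gamma(t)v\,|\,t\in\R,\ v\in S^{n-1}\}$, where $\gamma$ is a curve in the sector $0<\arg z<\alpha$; see \cite{Anciaux,JLT}. Take $\alpha=\pi/2m$ with $2m>n$. The images of this expander under $e^{2ij\alpha}$, $0\leq j<m$, are pairwise disjoint. Their union is an expander asymptotic to the $2m$ planes $e^{ij\alpha}\R^n$, $0\leq j<2m$. Multiplying it by $e^{i\alpha}$ gives a different expander with the same cone.
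\end{rmk}

\end{document}
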